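\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Conjugacy of minimal diffeomorphisms]{Conjugacy of minimal real-analytic diffeomorphisms of the torus is not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that topological conjugacy is a complete analytic, hence non-Borel, relation on the minimal real-analytic area-preserving diffeomorphisms of the 2-torus, and that it is not classifiable by countable structures. This solves a problem of Foreman and Weiss, and answers a question of Gorodetski for tori. The proof combines a variant of the Denjoy-Rees technique, in which the fibres are produced during the induction, with the Anosov-Katok method. To our knowledge, non-Borelness was not known for the minimal homeomorphisms of any closed manifold.
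\end{abstract}
\maketitle

\section{Introduction}
In 1962 Smale proposed to classify the diffeomorphisms of a given manifold up to topological conjugacy \cite{Sm}. The model for such a classification is Poincar\'e's theorem that a minimal circle homeomorphism is determined by its rotation number. In this paper we show that nothing of this kind is possible on the 2-torus, even for minimal diffeomorphisms that are real-analytic and preserve area.

There are two standard ways to prove that a classification is impossible. One can show that the relation is not a Borel set, or that it is not classifiable by countable structures. For measure isomorphism, non-Borelness was proved by Foreman, Rudolph and Weiss for ergodic transformations \cite{FRW}, and by Foreman and Weiss for smooth diffeomorphisms of the torus \cite{FW}. For topological conjugacy of $C^\infty$ diffeomorphisms, Foreman and Gorodetski proved non-Borelness in dimension at least five \cite{FG}. They, and independently Vejnar, later extended this to all manifolds (see the account in \cite{P2}). Peng excluded classification by countable structures in dimension at least two \cite{P1}. These results on topological conjugacy rely on fixed points and on smooth surgery. Foreman and Weiss, in posing the classification problem for surfaces, singled out the minimal case, and Gorodetski asked about the real-analytic one.

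\begin{question}[{\cite[Problem 2]{FW}; see also \cite{P2}}]\label{q1}
Is topological conjugacy a Borel relation on the minimal diffeomorphisms of a compact surface?
\end{question}

\begin{question}[{\cite[Question 1.1]{Open}}]\label{q2}
Is topological conjugacy a Borel relation on the real-analytic diffeomorphisms of a given closed manifold of dimension at least two?
\end{question}

Away from manifolds, minimal systems are by now well understood. Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak showed that conjugacy of Cantor minimal systems is not Borel \cite{DGKKK}. Dai, Deng, Shi, Wu and Yang showed that it is bireducible with isomorphism of countable graphs \cite{D1}, and that conjugacy of all minimal compact systems is a universal orbit equivalence relation \cite{D2}. On the torus, the best results we know of are due to Peng. He proved that $E_0$ reduces to conjugacy of minimal diffeomorphisms \cite{P1}. He also proved that the relation $E_{c_0}$, recalled in Section~\ref{basic}, reduces to conjugacy of minimal homeomorphisms \cite{P2}, which is therefore not classifiable by countable structures. Both $E_0$ and $E_{c_0}$ are Borel, so these results leave Question~\ref{q1} open even for homeomorphisms. We prove the following.

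\begin{theorem}\label{main}
For every $d\geq 2$ there is a compact family $\F$ of real-analytic, volume-preserving, minimal and uniquely ergodic diffeomorphisms of $\T^d$, all measurably isomorphic to a single translation, with the following properties.
\begin{enumerate}
\item Topological conjugacy is a complete analytic subset of $\F\times\F$. In particular it is not Borel.
\item $E_{c_0}$ is Borel reducible to topological conjugacy on $\F$. In particular the latter is not classifiable by countable structures.
\end{enumerate}
\end{theorem}

The members of $\F$ lift to entire maps, and $\F$ is compact for uniform convergence on complex strips. So all the $C^r$ topologies agree on $\F$, and conjugacy of minimal $C^r$ diffeomorphisms of $\T^d$ is not Borel for any $r\in\{0,1,\ldots,\infty,\omega\}$. Thus the answer to Question~\ref{q1} is negative, and so is the answer to Question~\ref{q2} for every torus.

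Our starting point is the Denjoy-Rees technique \cite{Rees}, \cite{BCL}, in the form used by Boro\'nski, Kennedy, Liu and Oprocha on the pseudo-circle \cite{BKLO}. One takes a limit of conjugates of a minimal map, while the conjugacies converge to a semi-conjugacy that blows up points to continua. In \cite{BKLO} the fibre is not prescribed: each new scale is chosen only after the earlier conjugacies are known. That freedom is used there to keep the topological type of the space, and we use it to keep the limit real-analytic. As in \cite{P2}, information is stored in the way the fibres are approached by nearby points. As in \cite{D2}, the conjugacies between our examples lift symmetries of one fixed base system.

The usual perturbations, supported in finitely many shrinking discs, cannot give a real-analytic limit. Ours commute with rational translations, following Anosov and Katok \cite{AK}. That method has already produced smooth and real-analytic diffeomorphisms that are semi-conjugate, but not conjugate, to a translation \cite{WZ}, \cite{WY}. For our purpose it causes two difficulties, because each perturbation is repeated along a periodic orbit and these orbits become dense. First, perturbations from different steps overlap, so one expects their effects to add up. This would lead to a summability condition, which is $F_\sigma$ and remains $F_\sigma$ after quantifying over the compact group of translations. Inequality \eqref{maxineq} below replaces the sum by a maximum. Second, a perturbation repeated along a finely distributed orbit cannot detect where a point lies at the previous scale, and we need consecutive scales to interact. We achieve this by changing the two coordinates of the translation vector alternately. The final coding of trees by elements of order two is in the spirit of \cite{FRW}.

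\section{Preliminaries and Some Auxiliary Constructions}
Here we fix the notation, recall the known facts that we need, and prepare the maps used in the induction.

\subsection{Basic Notation in Dynamics and Descriptive Set Theory}\label{basic}
We write $\T=\R/\Z$, and $\|v\|$ for the distance from $v\in\T$ to $0$. The translation by $\alpha$, on $\T^d$ or on $\R^d$, is denoted by $R_\alpha$. Homeomorphisms $f,f'$ are \emph{conjugate} if $K\circ f=f'\circ K$ for some homeomorphism $K$.

\begin{definition}
Let $R_\alpha$ be a minimal translation of $\T^d$. A \emph{blow-up} of $R_\alpha$ is a pair $(f,\psi)$, where $f$ is a volume-preserving homeomorphism of $\T^d$ and $\psi\colon\T^d\to\T^d$ is a continuous surjection, such that $\psi\circ f=R_\alpha\circ\psi$ and $\psi^{-1}(x)$ is a singleton for Lebesgue almost every $x$.
\end{definition}

The next lemma is standard.

\begin{lemma}\label{blowup}
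If $(f,\psi)$ is a blow-up of $R_\alpha$, then $f$ is minimal, uniquely ergodic and measurably isomorphic to $R_\alpha$. If $(f',\psi')$ is another blow-up of $R_\alpha$ and $K$ conjugates $f$ to $f'$, then $\psi'\circ K=R_\rho\circ\psi$ for some $\rho\in\T^d$.
\end{lemma}

\begin{proof}
The set $Z$ of points with one preimage is a $G_\delta$ set of full measure. Every $f$-invariant probability measure projects to Lebesgue measure, so it is the image of Lebesgue measure under $\psi^{-1}|_Z$. Hence $f$ is uniquely ergodic and $\psi$ is a measurable isomorphism. The invariant measure is the volume, which has full support, so $f$ is minimal.

Every $R_\alpha$-orbit accumulates on a point of $Z$, so two points in one fibre of $\psi$ are proximal. Conversely, proximal points lie in one fibre, because $R_\alpha$ is an isometry. Thus $K$ maps fibres onto fibres and induces a homeomorphism $k$ commuting with $R_\alpha$. The continuous map $x\mapsto k(x)-x$ is $R_\alpha$-invariant, hence constant.
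\end{proof}

An analytic subset of a Polish space is \emph{complete analytic} if every analytic subset of a zero-dimensional Polish space is its preimage under a continuous map. Such a set is not Borel. A \emph{binary tree} is a set of finite words in $\{0,1\}$ that is closed under taking initial segments. Binary trees form a compact metrizable space.

\begin{lemma}[see Section 27.A of \cite{Ke}]\label{trees}
The set of binary trees that have an infinite branch with infinitely many ones is complete analytic.
\end{lemma}

An equivalence relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $\Theta$ with $xEy\iff\Theta(x)E'\Theta(y)$. It is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in some countable language. Two sequences $\lambda,\lambda'\in[0,1]^{\N}$ are $E_{c_0}$-equivalent if $\lambda_n-\lambda_n'\to0$. The following is a consequence of Hjorth's turbulence theorem.

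\begin{lemma}[see \cite{Hj} and \cite{Ka}]\label{turb}
$E_{c_0}$ is not classifiable by countable structures.
\end{lemma}

We also use a familiar property of lacunary sequences.

\begin{lemma}\label{lacunary}
Let $m_1,m_2,\ldots$ be positive integers with $m_{i+1}\geq2m_i$, and let $y_i\in\T$. There is $r\in\R$ such that $\|m_ir-y_i\|\leq m_i/m_{i+1}$ for all $i$.
\end{lemma}

\begin{proof}
Put $r_0=0$ and choose $r_i$ with $m_ir_i=y_i$ in $\T$ and $|r_i-r_{i-1}|\leq1/(2m_i)$. The limit $r$ satisfies $|r-r_i|\leq 1/m_{i+1}$.
\end{proof}

\subsection{Entire Diffeomorphisms}
Let $\E$ be the group of area-preserving diffeomorphisms of $\R^2$ that commute with the integer translations and extend to biholomorphisms of $\mathbb C^2$. We give $\E$ the topology of uniform convergence of maps and their inverses on the strips $\{|\operatorname{Im}z|\leq n\}$, which are compact modulo $\Z^2$. An element of $\E$ induces a real-analytic diffeomorphism of $\T^2$, denoted by the same letter.

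The idea of the next lemma goes back to Anders\'en and Lempert \cite{AL}. Stronger results for Hamiltonian maps were proved by Berger and Turaev \cite{BT}.

\begin{lemma}\label{entire}
Let $S\colon\T^2\to\R$ be a smooth $R_\alpha$-invariant function. The time-one map of its Hamiltonian flow on $\R^2$ is a uniform $C^1$ limit of elements of $\E$ that commute with $R_\alpha$.
\end{lemma}

\begin{proof}
The Fourier series of $S$ converges in $C^\infty$ and involves only frequencies $\xi\in\Z^2$ with $\langle\xi,\alpha\rangle\in\Z$. So we may assume that $S$ is a finite sum of functions $r\cos(2\pi\langle\xi,x\rangle+\vartheta)$ with such frequencies. The flow of one summand has the form
\[
\varphi^t(x)=x+tr'\sin(2\pi\langle\xi,x\rangle+\vartheta)\,\xi^\perp,\qquad\langle\xi,\xi^\perp\rangle=0.
\]
It lies in $\E$ and commutes with $R_\alpha$. If $\varphi_1,\ldots,\varphi_k$ are the flows of the summands and $X$ is the Hamiltonian field of $S$, then $\varphi_1^{1/m}\circ\cdots\circ\varphi_k^{1/m}=\id+X/m+O(m^{-2})$ in $C^1$. By the convergence of Euler's method for $X$ and its variational equation, the $m$-th iterate of this map tends in $C^1$ to the time-one map of $X$.
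\end{proof}

\subsection{A Family of Shears}
Put $w=1/100$. Fix two smooth odd functions $a,c\colon\T\to\R$ with the following properties.
\begin{itemize}
\item $|a|\leq2w$ and $|a'|\leq1$, and $a(v)\neq0$ if and only if $0<\|v\|<6w$.
\item $a(v)=v$ for $v\in[0,w]$, and $a(v)\geq w$ for $v\in[w,4w]$.
\item $c\not\equiv0$, $|c|\leq w$, $|c'|\leq1/2$, and $\supp c\subset[\frac12-w,\frac12+w]$.
\end{itemize}
For $\beta\in[0,1]$ define
\[
F_\beta=a+\beta c.
\]
Since $a$ and $c$ have disjoint supports, $F_\beta$ is $1$-Lipschitz and $|F_\beta|\leq2w$. Let $\kappa\colon\R\to[-w,w]$ be the nearest point retraction. Then
\begin{equation}\label{kappa}
\kappa(F_\beta(t))=\kappa(t)\qquad\text{for all real } t\text{ with }|t|\leq4w.
\end{equation}

\begin{lemma}\label{profile}
Let $\beta,\beta'\in[0,1]$.
\begin{enumerate}
\item For all $v,v'\in\T$,
\begin{equation}\label{maxineq}
|F_\beta(v)-F_{\beta'}(v')|\leq\max\{\|v-v'\|,|\beta-\beta'|\}.
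\end{equation}
\item Suppose that there is $\theta\in\T$ such that for all $v,\bar v\in\T$,
\begin{equation}\label{implication}
F_{\beta'}(v+\theta)=F_{\beta'}(\bar v+\theta)\ \Longrightarrow\ \kappa(F_\beta(v))=\kappa(F_\beta(\bar v)).
\end{equation}
Then $\beta=\beta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $v'\notin\supp c$, then $F_{\beta'}(v')=F_\beta(v')$ and the left side is at most $\|v-v'\|$. The case $v\notin\supp c$ is symmetric. If both points lie in $\supp c$, the left side equals $|\beta c(v)-\beta'c(v')|$, which is at most $\frac12\|v-v'\|+w|\beta-\beta'|$.

(2) The supports of $F_\beta$ and $F_{\beta'}$ have measure less than $1/2$, so there is $\bar v$ with $F_\beta(\bar v)=F_{\beta'}(\bar v+\theta)=0$. By \eqref{implication}, translation by $\theta$ maps $\{F_\beta\neq0\}$ into $\{F_{\beta'}\neq0\}$. Both sets have the arcs $(-6w,0)$ and $(0,6w)$ as components, and all their other components are shorter. So the translation permutes these two arcs. It therefore preserves $[-6w,6w]$, and $\theta=0$.

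Now take $v$ with $c(v)\neq0$ and put $\bar v=\beta'c(v)\in[-w,w]$. Then $F_{\beta'}(v)=\bar v=F_{\beta'}(\bar v)$, and \eqref{implication} gives $\beta c(v)=\bar v=\beta'c(v)$.
\end{proof}

The shear $(U,V)\mapsto(U+F_\beta(V),V)$ preserves area when $\beta$ is constant. The next lemma allows $\beta$ to vary slowly. Let $A$ and $C$ be primitives of $a$ and $c$. They are $1$-periodic, because $a$ and $c$ are odd. We use the norm $|U|+|V|$ and the corresponding operator norm.

\begin{lemma}\label{shear}
For every $\eta>0$ there is $\delta\in(0,\eta]$ with the following property. Let $b\colon\R^2\to[0,1]$ be smooth, with all partial derivatives of orders one and two bounded by $\delta$. Put $S(U,V)=A(V)+b(U,V)C(V)$, and let $\varphi$ be the time-one map of the field $X=(\partial_VS,-\partial_US)$. Then at every point $(U,V)$, with $\beta=b(U,V)$,
\[
\big|\varphi(U,V)-(U+F_\beta(V),V)\big|\leq\frac\eta2,\qquad
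\left|D\varphi(U,V)-\begin{pmatrix}1&F_\beta'(V)\\0&1\end{pmatrix}\right|\leq\frac\eta2.
\]
\end{lemma}

\begin{proof}
For $\delta\leq1$, with constants depending only on $A$ and $C$,
\[
X=(a+bc,\,0)+O(\delta),\qquad DX=\begin{pmatrix}0&a'+bc'\\0&0\end{pmatrix}+O(\delta).
\]
Hence $V$ and $b$ change by $O(\delta)$ along a trajectory of duration one. On such a trajectory $X$ and $DX$ stay within $O(\delta)$ of the values of the displayed main terms at the initial point. The first estimate follows by integration. The second follows from Gronwall's inequality for the variational equation.
\end{proof}

\section{Real-analytic blow-ups of a minimal translation}

Let $I_1,I_2,\ldots$ be finite sets and let $G=\prod_{n\geq1}\T^{I_n}$. We write points of $G$ as $y=(y_n)$, where $y_n=(y_{n,s})_{s\in I_n}$. For each $n\geq1$ let $\B_n$ be a finite nonempty set of continuous functions $G\to[0,1]$ that depend only on $y_{n-1}$ and $y_n$ (only on $y_1$ if $n=1$). Let $\B=\prod_n\B_n$, with the product of the discrete topologies. This section is devoted to the following result.

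\begin{theorem}\label{realization}
There are a minimal translation $R_\alpha$ of $\T^2$ and blow-ups $(f_B,\psi_B)$ of $R_\alpha$, for $B\in\B$, such that $B\mapsto f_B$ is a continuous map into $\E$, and the following hold for all $B,B'\in\B$.
\begin{enumerate}[(a)]
\item If there is $y\in G$ with
\[
\lim_{n\to\infty}\ \sup_{z\in G}|B_n'(z+y)-B_n(z)|=0,
\]
then $f_B$ and $f_{B'}$ are conjugate.
\item If $\psi_{B'}\circ K=R_\rho\circ\psi_B$ for a homeomorphism $K$ of $\T^2$ and some $\rho$, then there is $y\in G$ with
\[
\lim_{n\to\infty}|B_n'(y)-B_n(0)|=0.
\]
\end{enumerate}
\end{theorem}

The diffeomorphisms are constructed in Section~\ref{induction}. In Section~\ref{semi} we obtain the semi-conjugacies and describe their fibres by a one-dimensional recursion. Parts (a) and (b) are deduced from this recursion in Sections~\ref{sufficient} and~\ref{necessary}.

Neither (a) nor (b) is affected if the members of $\B_n$ are changed by at most $1/n$. So we assume from now on that they are smooth, still with values in $[0,1]$.

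\subsection{The Inductive Construction}\label{induction}
Put $e_n=(1,0)$ for even $n$ and $e_n=(0,1)$ for odd $n$, and let $\pi_n$ be the coordinate along $e_n$. Put $\eta_n=2^{-n}$. For $n\geq1$ let $\delta_n\leq\eta_n$ be given by Lemma~\ref{shear} for $\eta=\eta_n$. Let $M_n\geq1$ bound, for each member of $\B_n$, the sum of the suprema of the absolute values of all its partial derivatives of orders one and two. Fix a decreasing sequence of positive numbers $\varepsilon_0,\varepsilon_1,\ldots$ with
\begin{equation}\label{eps}
M_n\varepsilon_{n-1}\leq\delta_n\qquad(n\geq1).
\end{equation}

We start with $Q_{-1}=Q_0=1$, with $\alpha_1=0\in\R^2$, and with a closed disc $W_1$ centred at $\alpha_1$. The \emph{block} of index $0$ consists of the single number $Q_0$. At step $n\geq1$ we are given $\alpha_n\in\mathbb Q^2$ and a closed disc $W_n$ centred at it, and we make three choices.

\medskip
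\noindent\emph{Frequencies.} The block of index $n$ consists of positive integers $N_{n,s}$, $s\in I_n$, followed by a positive integer $Q_n$. We take all of them to be multiples of the denominator of $\pi_n(\alpha_n)$. We also take them so large that, when the blocks are listed one after another, every number in the block of index $j$ is at most $\varepsilon_j$ times the next number in the list. In particular
\begin{equation}\label{growth}
N_{n,s}\leq\varepsilon_nQ_n,\qquad Q_{n-1}\leq\eta_nQ_n.
\end{equation}
Define homomorphisms $\chi_n\colon\T^2\to\T^{I_n}$ and $u_n\colon\T^2\to\T$ by
\[
\chi_n(x)=(N_{n,s}\pi_n(x))_{s\in I_n},\qquad u_n(x)=Q_n\pi_n(x).
\]
The \emph{coordinates of level $n$} on $\R^2$, and the norm of level $n$, are
\[
(U,V)=(Q_{n-1}\pi_{n-1}(x),\,Q_n\pi_n(x)),\qquad|x|_n=|U|+|V|.
\]
For $n=0$ this gives the usual $\ell^1$ norm. Note that $|x|_{n-1}\leq|x|_n$ and $|x|_0\leq|x|_n/Q_{n-1}$.

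\medskip
\noindent\emph{Conjugacies.} For $B_n\in\B_n$ put $b_n=B_n(\chi_{n-1},\chi_n)\colon\T^2\to[0,1]$, omitting $\chi_0$ if $n=1$. By \eqref{eps} and \eqref{growth}, the partial derivatives of $b_n$ of orders one and two in the coordinates of level $n$ are bounded by $\delta_n$. In particular
\begin{equation}\label{blip}
|b_n(x)-b_n(x')|\leq\eta_n|x-x'|_n.
\end{equation}
For $n\geq2$ the previous step will have ensured that $\pi_{n-1}(\alpha_n)=\pi_{n-1}(\alpha_{n-1})$. Hence $\chi_{n-1}$, $\chi_n$ and $u_n$ all vanish at $\alpha_n$, and the function $S=A(u_n)+b_nC(u_n)$ on $\T^2$ is $R_{\alpha_n}$-invariant. The field $(\partial_VS,-\partial_US)$ is the Hamiltonian field of $\pm S/(Q_{n-1}Q_n)$.

By Lemmas~\ref{shear} and~\ref{entire} we can choose, for each $B_n\in\B_n$, a map $h_n\in\E$ that commutes with $R_{\alpha_n}$ and satisfies, for all $x\in\R^2$,
\begin{gather}
\Big|h_n(x)-x-F_{b_n(x)}(u_n(x))\frac{e_{n-1}}{Q_{n-1}}\Big|_n\leq\eta_n,\label{h0}\\
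\left|Dh_n(x)-\begin{pmatrix}1&F'_{b_n(x)}(u_n(x))\\0&1\end{pmatrix}\right|\leq\eta_n.\label{h1}
\end{gather}
In \eqref{h1} the matrix and the operator norm refer to the coordinates of level $n$. For $B\in\B$ put
\[
H_n=h_1\circ\cdots\circ h_n,\qquad\psi_n=H_n^{-1},\qquad H_0=\psi_0=\id.
\]
These maps depend only on $B_1,\ldots,B_n$, so there are finitely many of them.

\medskip
\noindent\emph{The next translation.} For $\alpha_{n+1}\in\alpha_n+\mathbb Qe_{n+1}$ put
\[
f_n=H_n\circ R_{\alpha_{n+1}}\circ H_n^{-1},
\]
and let $f_0=\id$. Since $h_n$ commutes with $R_{\alpha_n}$, we have $f_{n-1}=H_n\circ R_{\alpha_n}\circ H_n^{-1}$, and this identity holds on $\mathbb C^2$. We can therefore choose $\alpha_{n+1}$ in the interior of $W_n$ and so close to $\alpha_n$ that, for all $B$,
\begin{equation}\label{conv}
|f_n^{\pm1}(z)-f_{n-1}^{\pm1}(z)|\leq2^{-n}\qquad\text{whenever }|\operatorname{Im}z|\leq n.
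\end{equation}
By avoiding finitely many values we also arrange that $\langle\xi,\alpha_{n+1}\rangle\notin\Z$ for all $\xi\in\Z^2$ with $|\xi|_0\leq n$ and $\pi_{n+1}(\xi)\neq0$. Let $W_{n+1}\subset W_n$ be a closed disc centred at $\alpha_{n+1}$, of radius at most $2^{-n}$, all of whose points satisfy these finitely many conditions. This finishes step $n$.

\medskip
The vectors $\alpha_n$ converge to a point $\alpha\in\bigcap_nW_n$. We have $\langle\xi,\alpha\rangle\notin\Z$ for every nonzero $\xi\in\Z^2$, so $R_\alpha$ is minimal. By \eqref{conv} the limit
\[
f_B=\lim_{n\to\infty}f_n
\]
exists in $\E$. The convergence is uniform in $B$, and $f_n$ depends only on $B_1,\ldots,B_n$. Hence $B\mapsto f_B$ is continuous.

\subsection{Construction of the Semi-conjugacy}\label{semi}
Fix $B\in\B$. By \eqref{h0} we have $|h_n(x)-x|_n\leq2w+\eta_n\leq1$. Since $\psi_{n-1}=h_n\circ\psi_n$, this gives
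\begin{equation}\label{small}
|\psi_{n-1}(p)-\psi_n(p)|_0\leq1/Q_{n-1}\qquad(p\in\R^2).
\end{equation}
So $\psi_n$ converges uniformly to a map $\psi=\psi_B$, which induces a continuous surjection of $\T^2$. Passing to the limit in $\psi_n\circ f_n=R_{\alpha_{n+1}}\circ\psi_n$ gives $\psi\circ f_B=R_\alpha\circ\psi$.

The maps $H_n$ need not converge, but they are controlled at their own scale.

\begin{lemma}\label{lipschitz}
For all $n$ and all $x,x'\in\R^2$ we have $|H_n(x)-H_n(x')|_0\leq8|x-x'|_n$.
\end{lemma}

\begin{proof}
In the coordinates of level $n$, the norm of level $n-1$ is $|U|+(Q_{n-2}/Q_n)|V|$. Since $|F_\beta'|\leq1$, the matrix in \eqref{h1} has norm at most $1+\eta_n$ as a map from $|\cdot|_n$ to $|\cdot|_{n-1}$. Hence $h_n$ is $(1+2\eta_n)$-Lipschitz between these norms. Finally $\prod_{n\geq1}(1+2\eta_n)\leq e^2<8$.
\end{proof}

Let $1\leq N\leq\infty$, and write $\psi_\infty=\psi$. For $p\in\R^2$, the \emph{offsets of $p$ at depth $N$} are the real numbers
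\[
t_n=Q_n\pi_n\big(\psi_n(p)-\psi_N(p)\big),
\]
defined for integers $0\leq n\leq N$. Each of them is a continuous function of the class of $p$ in $\T^2$.

\begin{lemma}\label{recursion}
Let $t_n$ be the offsets of $p$ at depth $N$, and let $x=\psi_N(p)$. For every integer $1\leq n\leq N$,
\begin{align}
\big|\psi_n(p)-x-t_ne_n/Q_n\big|_n&\leq\eta_n,\label{position}\\
\big|p-H_n(x+t_ne_n/Q_n)\big|_0&\leq8\eta_n,\label{location}\\
\big|t_{n-1}-F_{b_n(x)}(u_n(x)+t_n)\big|&\leq3\eta_n.\label{rec}
\end{align}
\end{lemma}

\begin{proof}
Write $p_j=\psi_j(p)$, so that $p_{j-1}=h_j(p_j)$ and
\[
p_n-x=\sum_{n<j\leq N}(p_{j-1}-p_j).
\]
Recall that $\pi_{n-1}=\pi_{n+1}$. By \eqref{h0}, this coordinate of the term $j=n+1$ is at most $1/Q_{n+1}$ in absolute value. By \eqref{small} and \eqref{growth}, the later terms have total norm at most $2/Q_{n+1}$. Therefore
\[
Q_{n-1}|\pi_{n-1}(p_n-x)|\leq3Q_{n-1}/Q_{n+1}\leq3\eta_n\eta_{n+1}\leq\eta_n.
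\]
This is \eqref{position}, and \eqref{location} follows by Lemma~\ref{lipschitz}.

By \eqref{small} we also have $|t_n|\leq2$. So $|p_n-x|_n\leq3$, and $|b_n(p_n)-b_n(x)|\leq3\eta_n$ by \eqref{blip}. Now
\[
t_{n-1}=Q_{n-1}\pi_{n-1}(h_n(p_n)-p_n)+Q_{n-1}\pi_{n-1}(p_n-x).
\]
The second term is at most $\eta_n$ in absolute value. By \eqref{h0}, the first is within $\eta_n$ of $F_{b_n(p_n)}(u_n(p_n))$, and $u_n(p_n)=u_n(x)+t_n$. Replacing $b_n(p_n)$ by $b_n(x)$ changes this value by at most $3w\eta_n\leq\eta_n$. This proves \eqref{rec}.
\end{proof}

In particular there is an absolute constant $n_0\geq2$ such that the offsets at depth $\infty$ of every point satisfy
\begin{equation}\label{bounded}
|t_n|\leq2w+3\eta_{n+1}\leq3w,\quad\text{and also}\quad\eta_n\leq w,\qquad\text{for }n\geq n_0.
\end{equation}

\begin{lemma}\label{isblowup}
The pair $(f_B,\psi_B)$ is a blow-up of $R_\alpha$.
\end{lemma}

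\begin{proof}
Only the condition on the fibres remains to be checked. Suppose that $n\geq n_0$ and $u_n(x)\in[\frac15,\frac3{10}]$, and let $\psi(p)=x$. By \eqref{bounded}, the point $u_n(x)+t_n$ lies outside the supports of $a$ and $c$. So $|t_{n-1}|\leq3\eta_n$ by \eqref{rec}. Then \eqref{location} and Lemma~\ref{lipschitz} give
\[
|p-H_{n-1}(x)|_0\leq8\eta_{n-1}+24\eta_n.
\]
Hence $\psi^{-1}(x)$ is a singleton whenever $u_n(x)\in[\frac15,\frac3{10}]$ for infinitely many $n$. This holds for almost every $x$. Indeed, by Weyl's theorem \cite[Chapter 1, Theorem 4.1]{KN}, for any sequence of distinct integers $m_i$ the sequence $m_ir$ is equidistributed modulo one for almost every $r$, and we may take $m_i=Q_{2i}$.
\end{proof}

\subsection{Lifting Translations to Conjugacies}\label{sufficient}
From now on $B,B'\in\B$ are fixed, and primes denote the objects associated with $B'$.

\begin{lemma}\label{lift}
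Under the hypothesis of Theorem~\ref{realization}(a), the maps $f_B$ and $f_{B'}$ are conjugate.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lacunary} to the list of the blocks of odd index, and to the list of the blocks of positive even index. We obtain the two coordinates of a vector $\rho\in\R^2$ such that
\[
\|N_{n,s}\pi_n(\rho)-y_{n,s}\|\leq\varepsilon_n,\qquad\|u_n(\rho)\|\leq\varepsilon_n\leq\eta_n\qquad(n\geq1,\ s\in I_n).
\]
By \eqref{eps}, replacing $y$ by $(\chi_j(\rho))_j$ changes $B_n'(z+y)$ by at most $\eta_n$. So the non-increasing sequence
\[
\gamma_n=\sup_{j\geq n}\ \sup_{x\in\T^2}|b_j'(x+\rho)-b_j(x)|
\]
tends to $0$. Define
\[
K_N=H_N'\circ R_\rho\circ H_N^{-1}.
\]
Then $K_N\circ f_N=f_N'\circ K_N$. It suffices to show that $K_N$ and $K_N^{-1}$ converge uniformly.

Fix a finite $N$ and $p\in\R^2$. Put $x=\psi_N(p)$ and $p'=K_N(p)$, so that $\psi_N'(p')=x+\rho$. Let $t_n$ and $t_n'$ be the offsets at depth $N$ of $p$ and $p'$, in their respective systems, and put $\Delta_n=|t_n-t_n'|$. We apply \eqref{rec} to both points, and replace $u_n(x+\rho)$ by $u_n(x)$ at the cost of $\eta_n$. By \eqref{maxineq} we get
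\[
\Delta_{n-1}\leq\max\{\Delta_n,\gamma_n\}+7\eta_n\qquad(1\leq n\leq N).
\]
Since $\Delta_N=0$ and $\eta_{n-1}=2\eta_n$, downward induction gives $\Delta_n\leq\gamma_{n+1}+7\eta_n$. Together with \eqref{position} this yields
\[
|\psi_n'(p')-\psi_n(p)-\rho|_n\leq\gamma_{n+1}+9\eta_n\qquad(1\leq n\leq N).
\]
The map $H_n'$ sends $\psi_n'(p')$ to $K_N(p)$, and $\psi_n(p)+\rho$ to $K_n(p)$. By Lemma~\ref{lipschitz},
\[
|K_N(p)-K_n(p)|_0\leq8(\gamma_{n+1}+9\eta_n).
\]
Thus $(K_N)$ is uniformly Cauchy. Exchanging $B$ with $B'$ and $\rho$ with $-\rho$ shows the same for $(K_N^{-1})$.
\end{proof}

\subsection{An Obstruction to Lifting}\label{necessary}

\begin{lemma}\label{rigid}
Let $K$ be a homeomorphism of $\T^2$ with $\psi'\circ K=R_\rho\circ\psi$. Then $b_n'(\rho)-b_n(0)\to0$.
\end{lemma}

\begin{proof}
Let $J\subset\N$ be any infinite set along which the limits
\[
b_n(0)\to\beta,\qquad b_n'(\rho)\to\beta',\qquad u_n(\rho)\to\theta
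\]
exist. By compactness it suffices to prove that $\beta=\beta'$. By Lemma~\ref{profile}(2) we only need to verify \eqref{implication}. All limits in $n$ below are taken along $J$.

The closed $3w$-neighbourhood of $\supp a\cup\supp c$ has measure at most $26w<1/2$. So we can choose $z_n\in[0,1)$ such that both $z_n$ and $z_n+u_{n+1}(\rho)$ lie outside it. For $v\in[0,1)$ put
\[
x^n(v)=\frac{v}{Q_n}e_n+\frac{z_n}{Q_{n+1}}e_{n+1},
\]
and choose $p^n(v)\in\T^2$ with $\psi(p^n(v))=x^n(v)$. Then $\psi'(K(p^n(v)))=x^n(v)+\rho$. Let $t_j^n(v)$ and $\tau_j^n(v)$ be the offsets at depth $\infty$ of $p^n(v)$ and $K(p^n(v))$, in their respective systems. For $x=x^n(v)$ we have $u_n(x)=v$ and $u_{n+1}(x)=z_n$, and by \eqref{growth},
\begin{equation}\label{test}
|x|_n\leq2,\qquad|x|_{n-1}\leq2\eta_n,\qquad0\leq Q_j\pi_j(x)\leq\eta_j\quad(1\leq j<n).
\end{equation}

By \eqref{bounded} and the choice of $z_n$, the recursion \eqref{rec} at level $n+1$ gives $t_n^n(v)\to0$ and $\tau_n^n(v)\to0$. By \eqref{blip} and \eqref{test}, we have $b_n(x^n(v))\to\beta$ and $b_n'(x^n(v)+\rho)\to\beta'$. So the recursion at level $n$ gives
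\begin{equation}\label{limits}
t_{n-1}^n(v)\to F_\beta(v),\qquad\tau_{n-1}^n(v)\to F_{\beta'}(v+\theta).
\end{equation}

Now assume that $F_{\beta'}(v+\theta)=F_{\beta'}(\bar v+\theta)$, and call this value $\tau$. We use \eqref{location} at level $n-1$, together with \eqref{test}, \eqref{limits} and Lemma~\ref{lipschitz}. They show that the distances from $K(p^n(v))$ and from $K(p^n(\bar v))$ to the point
\[
H_{n-1}'\big(\rho+\tau e_{n-1}/Q_{n-1}\big)
\]
tend to $0$. Since $K^{-1}$ is uniformly continuous, the distance between $p^n(v)$ and $p^n(\bar v)$ tends to $0$. For fixed $m$ the $m$-th offset is a continuous function on $\T^2$, so
\begin{equation}\label{fixedlevel}
t_m^n(v)-t_m^n(\bar v)\to0.
\end{equation}

It remains to pass from level $m$ to level $n-1$. Let $n_0\leq m<j<n$. By \eqref{bounded} and \eqref{test}, the real number $Q_j\pi_j(x^n(v))+t_j^n(v)$ has absolute value at most $4w$, and it is within $\eta_j$ of $t_j^n(v)$. Since $\kappa$ is $1$-Lipschitz, \eqref{rec} and \eqref{kappa} give
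\[
|\kappa(t_{j-1}^n(v))-\kappa(t_j^n(v))|\leq4\eta_j.
\]
Summing over $j$ we obtain $|\kappa(t_m^n(v))-\kappa(t_{n-1}^n(v))|\leq4\eta_m$, and the same holds for $\bar v$. By \eqref{limits} and \eqref{fixedlevel},
\[
|\kappa(F_\beta(v))-\kappa(F_\beta(\bar v))|\leq8\eta_m.
\]
As $m\geq n_0$ is arbitrary, \eqref{implication} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realization}]
The translation $R_\alpha$ and the continuous map $B\mapsto f_B$ were obtained in Section~\ref{induction}. The pairs $(f_B,\psi_B)$ are blow-ups by Lemma~\ref{isblowup}. Part (a) is Lemma~\ref{lift}. Part (b) follows from Lemma~\ref{rigid} with $y=(\chi_n(\rho))_n$, since then $b_n'(\rho)=B_n'(y)$ and $b_n(0)=B_n(0)$.
\end{proof}

\section{Proof of the Main Theorem}
We now choose the functions to which Theorem~\ref{realization} will be applied. Let $I_n$ be the set of binary words of length at most $n$, including the empty word $\emptyset$. Write $|s|$ for the length of a word $s$, and $\#s$ for the number of ones in it. For a binary tree $T$, for $\sigma\in\{0,\frac12\}$ and for $n\geq2$, let $B_n^{T,\sigma}(y)$ be the maximum of the following numbers:
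\begin{align}
&\|y_{n,\emptyset}-\sigma\|;\label{c1}\\
&\|2y_{n,s}\|&&\text{for }|s|\leq n;\label{c2}\\
&\|y_{n,s}-y_{n-1,s}\|\ \text{ and }\ \|y_{n,s}-y_{n,s0}-y_{n,s1}\|&&\text{for }|s|<n;\label{c3}\\
&\|y_{n,s}\|&&\text{for }|s|\leq n,\ s\notin T;\label{c4}\\
&2^{-\#s}\|y_{n,s}\|&&\text{for }|s|=n.\label{c5}
\end{align}
Put $B_1^{T,\sigma}=0$. The function $B_n^{T,\sigma}$ is determined by $\sigma$ and $T\cap I_n$.

\begin{proposition}\label{coding}
For a binary tree $T$ the following are equivalent.
\begin{enumerate}[(i)]
\item $T$ has an infinite branch with infinitely many ones.
\item There is $y\in G$ with $\sup_{z\in G}|B_n^{T,1/2}(z+y)-B_n^{T,0}(z)|\to0$.
\item There is $y\in G$ with $B_n^{T,1/2}(y)-B_n^{T,0}(0)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\zeta$ be a branch as in (i), and write $\zeta|n$ for its initial segment of length $n$. Put $y_{n,s}=\frac12$ if $s$ is an initial segment of $\zeta$, and $y_{n,s}=0$ otherwise. The number \eqref{c1} at $z+y$ with $\sigma=\frac12$ equals the number \eqref{c1} at $z$ with $\sigma=0$. Translation by $y$ does not change the numbers \eqref{c2}--\eqref{c4}. It changes the numbers \eqref{c5} by at most $2^{-\#(\zeta|n)}$, which tends to $0$. So (i) implies (ii). Taking $z=0$ shows that (ii) implies (iii).

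Assume (iii). Since $B_n^{T,0}(0)=0$, we have $B_n^{T,1/2}(y)\to0$. Choose $n_1\geq2$ such that $B_n^{T,1/2}(y)<\frac1{10}$ for $n\geq n_1$. For these $n$, \eqref{c2} shows that $y_{n,s}$ is within $\frac1{20}$ of a unique element $\omega_{n,s}$ of the subgroup $\{0,\frac12\}$ of $\T$. Replacing $y$ by $\omega$ in \eqref{c1}, \eqref{c3} and \eqref{c4}, for $n>n_1$, gives norms of elements of this subgroup that are less than $\frac14$. So they vanish. In particular $\omega_s=\omega_{n,s}$ does not depend on $n\geq\max\{n_1,|s|\}$, and
\[
\omega_\emptyset=\tfrac12,\qquad\omega_s=\omega_{s0}+\omega_{s1},\qquad\omega_s=0\ \text{ for }s\notin T.
\]
If $\omega_s=\frac12$, then $\omega_{s0}=\frac12$ or $\omega_{s1}=\frac12$. Hence there is a branch $\zeta$ of $T$ with $\omega_{\zeta|n}=\frac12$ for all $n$. By \eqref{c5},
\[
\tfrac9{20}\,2^{-\#(\zeta|n)}\leq B_n^{T,1/2}(y)\qquad(n\geq n_1).
\]
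The right side tends to $0$, so $\zeta$ has infinitely many ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\B_n$ consist of all the functions $B_n^{T,\sigma}$ and of the constants $0,\frac1n,\frac2n,\ldots,1$. This set is finite, so Theorem~\ref{realization} provides $\alpha$ and the blow-ups $(f_B,\psi_B)$. Choose $\alpha^*\in\T^{d-2}$ such that the translation of $\T^d$ by $(\alpha,\alpha^*)$ is minimal, and put
\[
g_B=f_B\times R_{\alpha^*},\qquad\F=\{g_B:B\in\B\}.
\]
For $d=2$ this means $g_B=f_B$. The family $\F$ is compact, and it consists of real-analytic volume-preserving diffeomorphisms. Each pair $(g_B,\psi_B\times\id)$ is a blow-up of $R_{(\alpha,\alpha^*)}$. By Lemma~\ref{blowup}, $g_B$ is minimal, uniquely ergodic and measurably isomorphic to this translation.

If the hypothesis of Theorem~\ref{realization}(a) holds, then $g_B$ and $g_{B'}$ are conjugate. In the other direction, by Lemma~\ref{blowup} any conjugacy from $g_B$ to $g_{B'}$ covers a translation by some $(\rho,\rho^*)\in\T^2\times\T^{d-2}$. It therefore maps $\T^2\times\{0\}$ onto $\T^2\times\{\rho^*\}$, and its restriction is a homeomorphism $K$ of $\T^2$ with $\psi_{B'}\circ K=R_\rho\circ\psi_B$. So the conclusion of Theorem~\ref{realization}(b) holds whenever $g_B$ and $g_{B'}$ are conjugate.

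By these two facts and Proposition~\ref{coding}, the continuous map
\[
T\longmapsto\big(g_{B^{T,0}},\,g_{B^{T,1/2}}\big)\in\F\times\F
\]
sends $T$ to a conjugate pair if and only if $T$ has an infinite branch with infinitely many ones. The conjugacy relation is analytic, being the projection of a closed subset of $\F\times\F\times\operatorname{Homeo}(\T^d)$. By Lemma~\ref{trees} it is complete analytic. This proves (1).

For $\lambda\in[0,1]^{\N}$ let $B_n^\lambda$ be the constant $\lfloor n\lambda_n\rfloor/n$. The map $\lambda\mapsto g_{B^\lambda}$ is Borel. For constant functions, the hypothesis of Theorem~\ref{realization}(a) and the conclusion of Theorem~\ref{realization}(b) coincide. Hence $g_{B^\lambda}$ and $g_{B^{\lambda'}}$ are conjugate if and only if $\lambda_n-\lambda_n'\to0$. Together with Lemma~\ref{turb}, this proves (2).
\end{proof}

\begin{Remark}
Theorem~\ref{main} does not determine the exact position of this conjugacy relation under Borel reducibility. Our method also does not apply to the Klein bottle, the only other closed connected surface that carries a minimal homeomorphism, because it needs translations in two independent directions.
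\end{Remark}

\end{document}
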